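\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
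\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}

\title[Betti cohomology under theta lifting]{Betti cohomology under theta lifting:\\ torsion classes and periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a theta correspondence on the integral Betti cohomology of unitary groups of equal rank over a number field with complex places. It is defined on torsion classes, preserves the degree, and commutes with the Hecke operators at split places. It acquires no denominators in the tower of $p$-power levels, and so gives a $\GL_n(F_p)$-equivariant map on completed cohomology. On tempered classes it is the automorphic theta lift multiplied by a nonzero constant, the same in all degrees. The kernel comes from the coherent cohomology of an indefinite line bundle on a CM abelian scheme. For $\PGL_2$ over an arbitrary totally imaginary field, given one nonvanishing toric period, we deduce that the Jacquet--Langlands correspondence preserves the period matrices in every degree and transfers Hida families.
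\end{abstract}

\maketitle

\section*{Introduction}

The Betti--Whittaker periods of a cohomological cuspidal representation of $\GL_n$ over a number field $F$ record the position of the Betti rational structure in the lowest and highest degrees of cuspidal cohomology. Castellano, Chen, Darshan and Raghuram \cite{CCDR} determined their behavior under duality by realizing duality as an automorphism of the locally symmetric space; see also Jin--Liu--Sun \cite{JLS}. A geometric map gives more than a relation between two numbers, since it acts in the intermediate degrees and on torsion as well. Automorphisms, however, cannot compare different groups.

\smallskip

When $F$ has complex places, two basic conjectures ask for such a comparison. Prasanna and Venkatesh \cite{PV} predict that the period matrices in all degrees are governed by one motivic cohomology group, and hence do not depend on the inner form. Calegari and Venkatesh \cite{CV} predict a Jacquet--Langlands correspondence for torsion classes. Their theorems compare the orders of homology groups, by means of analytic torsion, and do not produce a map between these groups. For Shimura varieties, Ichino and Prasanna \cite{IP} realized the Jacquet--Langlands correspondence for $\GL_2$ by a rational Hodge class. For torsion classes, Treumann and Venkatesh \cite{TV} obtained cases of functoriality modulo $p$ from automorphisms of order $p$.

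\smallskip

In this article we construct the map, for unitary groups of any rank. Let $F$ be a number field with $r\ge1$ complex places, $K$ an imaginary quadratic field not contained in $F$, and $E=FK$. Let $V$ and $W$ be Hermitian spaces over $E$ of dimension $n$, positive definite at the real places, with $V$ anisotropic. The associated locally symmetric spaces $Y_V$ and $Y_W$ are not Shimura varieties. Let $p$ be an odd prime split in $K$, and $R\subset\Qb$ a valuation ring above $p$. For every $R$-module $N$, every degree $i$, and every level at $p$, we define maps
\[
\Theta:H^i(Y_V,N)\longrightarrow H^i(Y_W,N).
\]
The principal result consists of Theorems~\ref{thm:integral} and~\ref{thm:comparison}. The first says that these maps commute with Hecke operators and form a $\GL_n(F\otimes\Q_p)$-equivariant map in the limit over the levels. The second identifies them, for $N=\C$, with the automorphic theta lift, up to a nonzero constant which does not depend on $i$. In particular, theta lifting preserves the whole graded Betti $\Qb$-structure of a tempered representation up to a single scalar. The comparison is made for constant coefficients, which is the setting of \cite{PV} and \cite{CV}. No Galois representations are used, and $F$ need not contain a CM field.

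\smallskip

Sections~\ref{sec:prelims} and~\ref{sec:coh} fix the notation. In Section~\ref{sec:class} we construct the kernel of $\Theta$. A lattice in $\Hom_E(V,W)$ defines a CM abelian variety with a line bundle of index $rn^2$, and $rn^2$ is also the dimension of $Y_V$. The equivariant coherent cohomology of this line bundle, restricted to the origin, gives a class of the correct degree on $Y_V\times Y_W$, and good reduction makes it integral. The idea of obtaining group cohomology classes from equivariant coherent cohomology of CM abelian schemes is due to Kings and Sprang \cite{KS}, who applied it to the Poincar\'e bundle to construct Eisenstein classes; see also \cite{BCG}. For positive line bundles, the algebraic model of the Weil representation goes back to Mumford \cite{Tata} and Shimura \cite{Sh}, and $p$-adic measures were attached to CM theta functions by Bannai and Kobayashi \cite{BK}. Cocycles with values in the Weil representation go back to \cite[Ch.~VIII]{BW} and \cite{KM}.

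\smallskip

The main theorems are stated and proved in Section~\ref{sec:main}. The comparison theorem requires that the archimedean kernel act by the same scalar in all degrees. This local problem is postponed to Section~\ref{sec:arch}, where it is solved by showing that the kernel behaves like a Thom form of the diagonal.

\smallskip

Section~\ref{sec:JL} gives two applications for $n=2$, where the theta correspondence is a form of the Jacquet--Langlands correspondence, as in Harris \cite{Ha}. Let $F$ be totally imaginary, and let $\Pi$ be a cuspidal representation of $\PGL_2$ of parallel weight two which comes from a quaternion division algebra $B$. Suppose that one toric period of a prescribed infinity type is nonzero. Theorem~\ref{thm:JL} shows that the period matrices for $B$ and for $\PGL_2$ agree in all the degrees $r,\dots,2r$, over $\Qb$ and up to a common scalar. Theorem~\ref{thm:Hida} shows that the Hida families through $\Pi$ come from $B$. Such families may have only finitely many classical points \cite{CM}, so they are out of reach of the interpolation argument of \cite{Ch}. In Section~\ref{sec:variation} we treat $p$-adic coefficient systems, and show that an isomorphism modulo $p$ at one level implies a torsion correspondence in the entire tower.

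\smallskip

The conjectures of \cite{PV} and \cite{CV} are not proved here. The construction and the comparison theorem require no nonvanishing hypothesis, but the applications do. We do not show that a nonzero toric period always exists, nor that $\Theta$ is nonzero on every torsion eigensystem.

\section{Preliminaries}\label{sec:prelims}

\subsection{Fields and characters}
We regard $K\subset\Qb\subset\C$ as fixed, and identify each archimedean completion of $E=F\otimes_\Q K$ with $\C$ compatibly with $K\subset\C$. Write $\A$ for the ad\`eles of $F$, and $\eta$ for the quadratic character of $E/F$.

Fix an odd prime $p$ split in $K$ and a valuation ring $R\subset\Qb$ above $p$, with residue field $k$. Write $p\cO_K=\frp\bar\frp$, where $\bar\frp$ lies under the maximal ideal of $R$. Put $F_p=F\otimes\Q_p$ and $\cO_p=\cO_F\otimes\Z_p$.

Fix a Hecke character $\nu$ of $K$, unramified at $p$, such that
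\[
\nu_\infty(z)=z,\qquad \nu|_{\A_\Q^\times}=\eta_{K/\Q}\,|\cdot|,
\]
and put $\nu_E=\nu\circ N_{E/K}$.

\subsection{Unitary groups}
Let $V$ and $W$ be as in the introduction, and put
\[
G=\U(V),\qquad H=\U(W),\qquad J=G\times H .
\]
The quotient $[G]=G(F)\backslash G(\A)$ is compact. For a place $v$ of $F$ split in $E$, choose a place $w\mid v$ and bases of $V_w$ and $W_w$. These identify both $G_v$ and $H_v$ with $\GL_n(F_v)$. If $v\mid p$ we take $w\mid\frp$, and at almost all places we use fixed global bases. Every complex place is split, and at a real place both groups are $\U(n)$. Thus $G_\infty=H_\infty$. Let $\frg_\infty$ be the complexified Lie algebra of this group and $C_\infty$ its standard maximal compact subgroup. Put
\[
X=G_\infty/C_\infty=(\GL_n(\C)/\U(n))^r,\qquad q=\dim X=rn^2,
\]
and fix an orientation of $X$.

\subsection{The Weil representation}\label{sec:weil}
Regard $\V=\Hom_E(V,W)$ as a Hermitian space over $K$, with the form $\mathsf H(x,y)=\mathrm{Tr}_{E/K}\tr(y^\dagger x)$. Here $y^\dagger$ is the adjoint of $y$. The action $(g,h)x=hxg^{-1}$ maps $\mathrm{Res}_{F/\Q}J$ to $\U(\V)$. The complex space $\V_\infty=\V\otimes\R$ has signature $(n^2,0)$ at each real place of $F$ and $(n^2,n^2)$ at each complex place. Its negative index is therefore $q$.

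Put $\langle x,y\rangle=|d_K|^{-1/2}\,\mathrm{Im}\,\mathsf H(x,y)\in\Q$. Let $\rho$ be the smooth Schr\"odinger representation of the ad\`elic Heisenberg group of $\V$, on the space $\omega=\omega_\infty\otimes\omega_f$. Its central character $\psi$ is one of the two standard characters of $\A_\Q/\Q$; the sign is fixed in \S\ref{sec:dolbeault}. The character $\nu$ determines an action $\omega$ of $\U(\V)(\A_\Q)$ on the same space \cite{Ku}, normalized as follows. Suppose that $\ell$ is a place of $\Q$ and $\V_\ell=(M\oplus M')\perp\V^0$, with $M$ and $M'$ isotropic $K_\ell$-submodules. Then $\omega_\ell=\cS(M)\otimes\omega^0$, and $m\in\GL_{K_\ell}(M)$ acts by
\begin{equation}\label{eq:levi}
\omega(m)\phi(x)=\nu_\ell(\det m)^{-1}\phi(m^{-1}x).
\end{equation}
In this model $\rho(M)$ acts by translations and $\rho(M')$ by multiplication by characters. The theta functional $\theta:\omega\to\C$ is invariant under $\V$ and under $\U(\V)(\Q)$.

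At a split place $v$ take $M=\V_w=M_n(F_v)$. For $\phi\in\cS(M_n(F_v))$ define a function on $\GL_n(F_v)$ by
\[
\phi^\sharp(x)=\nu_{E,w}(\det x)^n\phi(x).
\]
It determines $\phi$, and \eqref{eq:levi} becomes
\begin{equation}\label{eq:sharp}
(\omega(g,h)\phi)^\sharp(x)=\phi^\sharp(h^{-1}xg).
\end{equation}

\subsection{Theta lifts}
The lift of an automorphic form $f$ on $G$ with respect to $\phi\in\omega$ is
\[
\theta_\phi(f)(h)=\int_{[G]}\theta(\omega(g,h)\phi)f(g)\,dg .
\]
Let $v$ be split, and let $\sigma_v$ be an irreducible generic unitary representation of $\GL_n(F_v)$. The central value of the Godement--Jacquet integral \cite{GJ},
\begin{equation}\label{eq:GJ}
Z_v(\phi\otimes u)=\int_{\GL_n(F_v)}\phi^\sharp(x)\,\sigma_v(x)u\,d^\times x,
\end{equation}
is defined, since the local $L$-factor has no pole at $1/2$. By \eqref{eq:sharp}, $Z_v:\omega_v\otimes\sigma_v\to\sigma_v$ is $G_v$-invariant and $H_v$-equivariant. If $\sigma_v$ is tempered, the matrix coefficients of \eqref{eq:GJ} converge absolutely.

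Let $\pi_\infty$ be the irreducible tempered $(\frg_\infty,C_\infty)$-module for which
\[
\cH^\bullet=H^\bullet(\frg_\infty,C_\infty;\pi_\infty)
\]
is nonzero. It is trivial at the real places. At such a place let $Z_v$ be the orthogonal projection onto the vacuum line, on which $J_v$ acts trivially by Proposition~\ref{prop:cocycle} below. Put $Z=\bigotimes_{v\mid\infty}Z_v$. This map is nonzero.

\begin{lemma}\label{lem:howe}
Let $\iota$ be a $(\frg_\infty,C_\infty)$-map from $\pi_\infty$ to the automorphic forms on $G$, and let $\Phi\in\omega_f$. Suppose that the forms $\theta_{\phi\otimes\Phi}(\iota u)$ are cuspidal, for all $C_\infty\times C_\infty$-finite $\phi\in\omega_\infty$ and all $u\in\pi_\infty$. Then there is a unique $(\frg_\infty,C_\infty)$-map $\iota_\Phi$ from $\pi_\infty$ to the cusp forms on $H$ such that
\[
\theta_{\phi\otimes\Phi}(\iota u)=\iota_\Phi\bigl(Z(\phi\otimes u)\bigr).
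\]
\end{lemma}

\begin{proof}
By Howe \cite{Ho}, the $G_\infty$-coinvariants of $\omega_\infty\otimes\pi_\infty$ have finite length and a unique maximal submodule. That submodule is the kernel of $Z$. The theta lift factors through the coinvariants, and its image is semisimple because it consists of cusp forms.
\end{proof}

The cuspidality assumption is automatic when $W$ is anisotropic.

\section{Cohomology of locally symmetric spaces}\label{sec:coh}

\subsection{Betti cohomology}
For a neat open compact subgroup $U_V\subset G(\A_f)$ put
\[
Y_V(U_V)=G(F)\backslash X\times G(\A_f)/U_V .
\]
This is a closed oriented manifold of dimension $q$. Define $Y_W(U_W)$ in the same way, and for $U=U_V\times U_W$ put $Y(U)=Y_V(U_V)\times Y_W(U_W)$. By Shapiro's lemma,
\begin{equation}\label{eq:ext}
H^\bullet(Y(U),R)=\Ext^\bullet_{R[J(F)]}\bigl(R[J(\A_f)/U],R\bigr).
\end{equation}
Restriction, corestriction and translation are induced by the evident maps between the modules $R[J(\A_f)/U]$. Hecke operators are composites of these three operations.

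A map $\iota$ as in Lemma~\ref{lem:howe}, with values in the $U_V$-invariant forms, induces
\[
\iota_*:\cH^\bullet\longrightarrow H^\bullet(Y_V(U_V),\C),
\]
and likewise for $H$. This is injective when $\iota$ is nonzero and cuspidal \cite[Cor.~5.5]{Bo}. A complex cohomology class is called \emph{algebraic} if it comes from cohomology with coefficients in $\Qb$.

\subsection{Kernels}
A class $\vartheta\in H^q(Y(U),R)$ defines, for every $R$-module $N$, a map
\begin{equation}\label{eq:kernel}
H^i(Y_V(U_V),N)\longrightarrow H^i(Y_W(U_W),N),\qquad
\alpha\longmapsto\pr_{2*}(\vartheta\cup\pr_1^*\alpha),
\end{equation}
where $\pr_{2*}$ is the slant product with the fundamental class of $Y_V(U_V)$. In de Rham cohomology $\pr_{2*}$ is integration along the fibre, with the convention $\pr_{2*}(\kappa\wedge\pr_2^*\beta)=\pr_{2*}(\kappa)\wedge\beta$.

\section{The theta class}\label{sec:class}

\subsection{Line bundles on CM abelian schemes}
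Call a $\Z$-lattice $L\subset\V$ \emph{even} if $\langle L,L\rangle\subset2\Z$. The torus $\V_\infty/L$ is isogenous to a power of an elliptic curve with complex multiplication by $K$. It is therefore the complex fibre of an abelian scheme $A_L$ over $R$, and all homomorphisms between such tori extend over $R$.

For even $L$, the form $|d_K|^{-1/2}\mathsf H$ and the trivial semicharacter define an Appell--Humbert line bundle on $\V_\infty/L$, rigidified at the origin. It is symmetric, so it descends to $\Qb$, and it extends uniquely to a rigidified line bundle $\cL_L$ on $A_L$. It is nondegenerate of index $q$. By Mumford's index theorem \cite[\S16]{Mu} and semicontinuity, its cohomology on every fibre is concentrated in degree $q$. Hence $H^i(A_L,\cL_L)$ vanishes for $i\ne q$ and is free over $R$ for $i=q$.

Rigidified line bundles have no nontrivial automorphisms. The $\cL_L$ are therefore canonically compatible with the isogenies $A_{L'}\to A_L$ for $L'\subset L$, and with the isomorphisms $\gamma:A_L\to A_{\gamma L}$ for $\gamma\in J(F)$. Using Godement resolutions, we obtain a complex of $R[J(F)]$-modules $\varinjlim_LR\Gamma(A_L,\cL_L)$ whose only cohomology is the torsion-free module
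\[
\bS=\varinjlim_LH^q(A_L,\cL_L).
\]
Restriction to the origin maps this complex to $R$. This defines an element
\begin{equation}\label{eq:e}
\mathbf e\in\Ext^q_{R[J(F)]}(\bS,R).
\end{equation}

\subsection{The Dolbeault complex}\label{sec:dolbeault}
Put $\hat L=L\otimes\hat\Z$. We choose the sign of $\psi$ so that
\[
\phi\otimes\Phi\longmapsto\bigl(z\mapsto\theta(\rho(z)\phi\otimes\Phi)\bigr),\qquad z\in\V_\infty,
\]
identifies $\omega_\infty\otimes\omega_f^{\hat L}$ with the smooth sections of $\cL_L$, written in the unitary trivialization. This is the classical description of functions on a Heisenberg nilmanifold; see \cite{Tata}. The Dolbeault complex of $\cL_L$ becomes $D^\bullet\otimes\omega_f^{\hat L}$, where
\[
D^\bullet=\textstyle\bigwedge^\bullet(\V_\infty^{0,1})^*\otimes\omega_\infty,\qquad
d_D=\sum_a d\bar z_a\otimes\rho(\partial/\partial\bar z_a).
\]
Since $\theta$ is invariant, $\gamma\in J(F)$ acts by its natural action on $D^\bullet$ tensored with $\omega_f(\gamma)$. Restriction to the origin is $\theta$ in degree $0$ and is zero in higher degrees. By Riemann--Roch, $H^q(A_L,\cL_L)$ has rank $[L^\vee:L]^{1/2}=\dim\omega_f^{\hat L}$. Thus $H^\bullet(D)$ is a line, placed in degree $q$.

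\subsection{An explicit cocycle}\label{sec:cocycle}
The complex $D$ is a tensor product of complexes $D_v$ over the archimedean places of $F$. At a real place let $\tilde\varphi_v=\varphi_v\in D_v^0$ be the vacuum vector.

Let $v$ be complex, and write $\V_v=M\oplus M'$ with $M=\V_w=M_n(\C)$. On $\cS(M)$ the antiholomorphic vectors of $M$ act by the $\partial/\partial\bar x_{ij}$, and those of $M'$ act by multiplication by the $x_{ij}$. Hence
\[
D_v=\cS(M)\otimes\textstyle\bigwedge^\bullet(d\bar x_{ij},e_{ij}),\qquad d_D=\bar\partial+\tr(ex),
\]
where $e=(e_{ij})$ is a nonzero multiple of the $M^*$-valued $(0,1)$-form on $M'$ given by $\mathsf H$. We identify $M^*$ with $M_n(\C)$ by the trace.

The factor of $X\times X$ at $v$ is the space of pairs $(a,b)$ of positive Hermitian matrices, regarded as metrics on $V_w$ and $W_w$. Put $\xi=a^{-1}x^*b\in M^*$, and let $d$ be the exterior derivative in $(a,b)$. Define the Cauchy--Fantappi\`e type forms
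\begin{equation}\label{eq:phi}
\tilde\varphi_v=\exp(-\tr\xi x)\bigwedge_{i,j}\bigl((d+\bar\partial)\xi_{ij}-e_{ij}\bigr),\qquad
\varphi_v=\exp(-\tr\xi x)\bigwedge_{i,j}d\xi_{ij}.
\end{equation}
Put $\tilde\varphi=\bigotimes_v\tilde\varphi_v$ and $\varphi=\bigotimes_v\varphi_v$. Then $\tilde\varphi$ has total degree $q$ in $\Omega^\bullet(X\times X;D^\bullet)$, and $\varphi$ is its component with values in $D^0=\omega_\infty$.

\begin{proposition}\label{prop:cocycle}
The form $\tilde\varphi$ is closed and $J_\infty$-invariant, and its restriction to any point of $X\times X$ generates $H^q(D)$. At a real place, $J_v$ fixes the vacuum vector.
\end{proposition}

\begin{proof}
Let $v$ be complex. Since $(d+\bar\partial)x=0$, we have
\[
(d+d_D)\tilde\varphi_v=-\tr\bigl(((d+\bar\partial)\xi-e)x\bigr)\wedge\tilde\varphi_v=0 .
\]
Let an element of $J_v$ act on $M$ by $m$. Both $\xi$ and $e$ are equivariant with values in $M^*$, so pullback by $m^{-1}$ multiplies $\tilde\varphi_v$ by $\det m$. As $\nu_\infty(z)=z$, formula \eqref{eq:levi} shows that $\tilde\varphi_v$ is $J_v$-invariant.

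Taking the coefficient of $\bigwedge e_{ij}$ at $x=0$ is a chain map $D_v\to\C[-n^2]$, and it sends the restriction of $\tilde\varphi_v$ to a point to $\pm1$. At a real place, projection to the vacuum is a chain map $D_v\to\C$. The restriction of $\tilde\varphi$ to a point therefore generates $H^q(D)$. Its class does not depend on the point, since $\tilde\varphi$ is closed.

The group $\U(\V)(\R)$ acts on the line $H^q(D)$ by a character of the determinant. This character is trivial on $J_v$ for complex $v$, and the determinant maps such a $J_v$ onto $\U(1)$. So the character is trivial. At a real place $J_v$ preserves the vacuum line, and hence acts trivially on it.
\end{proof}

We use this generator of $H^q(D)$ to identify $\bS\otimes_R\C$ with $\omega_f$. The identification is $J(F)$-equivariant.

\subsection{Algebraic and integral vectors}
Call $\Phi\in\omega_f$ \emph{algebraic} if it lies in $\bS_{\Qb}=\bS\otimes_R\Qb$. Call it \emph{integral} if all its $J(\A_f)$-translates lie in $\bS$.

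\begin{lemma}\label{lem:algebraic}
The module $\bS$ is stable under $\rho(t)$ for $t\in\V\otimes\hat\Z$, and $\bS_{\Qb}$ is stable under $J(\A_f)$. Every algebraic vector has a nonzero integer multiple which is integral.
\end{lemma}

\begin{proof}
By smoothness and density, it suffices for the first claim to take $t\in\V$. If $L$ is small enough, then $L+\Z t$ is even. In that case $\rho_f(t)$ is induced by a deck transformation of $A_L\to A_{L+\Z t}$, which is defined over $R$.

For $j\in J(\A_f)$, both $\bS_{\Qb}$ and $\omega(j)\bS_{\Qb}$ are $\Qb$-forms of the irreducible admissible representation $\rho_f$. By Schur's lemma they differ by a scalar $c(j)\in\C^\times/\Qb^\times$. The homomorphism $c$ is trivial on $J(F)$ and on the stabilizer of a nonzero algebraic vector. By finiteness of the class number it has finite image. Since $\C^\times/\Qb^\times$ is torsion-free, $c$ is trivial.

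Finally, the translates of a vector form finitely many $J(F)$-orbits, and $J(F)$ preserves $\bS$.
\end{proof}

The next proposition bounds the denominators uniformly in the level at $p$. Recall that $\omega_p=\cS(\V_\frp)$ with $\V_\frp=M_n(F_p)$. Put $M_0=M_n(\cO_p)$, and let $M_0^\vee\subset\V_{\bar\frp}$ be the dual lattice. Call $\Phi\in\omega_f^p$ \emph{uniformly integral} if $f\otimes\Phi$ is integral for every locally constant function $f:\GL_n(\cO_p)\to R$.

\begin{proposition}\label{prop:uniform}
If $\one_{M_0}\otimes\Phi$ is algebraic, then a nonzero integer multiple of $\Phi$ is uniformly integral. Such vectors $\Phi$ span $\omega_f^p$.
\end{proposition}

\begin{proof}
The space $\one_{M_0}\otimes\omega_f^p$ is the union of the spaces $H^q(A_L,\cL_L)\otimes\C$ over the even lattices with $L_p=M_0\oplus M_0^\vee$. This proves the second claim.

Suppose that $\one_{M_0}\otimes\Phi'\in H^q(A_L,\cL_L)$ for such an $L$. For $s\ge0$, let $L_s\subset L_s'$ be the even lattices which agree with $L$ away from $p$ and have $p$-parts
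\[
p^sM_0\oplus M_0^\vee\qquad\text{and}\qquad p^sM_0\oplus p^{-s}M_0^\vee .
\]
The kernel of $A_{L_s}\to A_{L_s'}$ is $A_{L_s}[\bar\frp^s]$. The ring $\cO_K\otimes\Z_p$ acts on the Lie algebra of the $p$-divisible group through its factor at $\bar\frp$. So $A_{L_s}[\bar\frp^\infty]$ has dimension equal to its height, and the kernel is a diagonalizable group scheme over $R$. It acts on $H^q(A_{L_s},\cL_{L_s})$, and the projector onto its invariants preserves this $R$-module.

Over $\C$ this projector is the average of $\rho$ over $p^{-s}M_0^\vee/M_0^\vee$, which takes $\one_{M_0}$ to $\one_{p^sM_0}$. Hence $\one_{p^sM_0}\otimes\Phi'\in\bS$. Translating by $\rho(M_0)$, we get $f\otimes\Phi'\in\bS$ for every locally constant $f:M_0\to R$.

Now let $U^p$ fix $\Phi$. By weak approximation, the finite set $J(F)\backslash J(\A_f)/\GL_n(\cO_p)^2U^p$ has representatives $j_a\in J(\A_f^p)$. After scaling $\Phi$, the preceding argument applies to each $\Phi'=\omega(j_a)\Phi$. The group $\GL_n(\cO_p)^2$ acts on functions on $\GL_n(\cO_p)$ by translations, because $\nu$ is unramified at $p$. Thus every translate of $f\otimes\Phi$ lies in $\bS$.
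\end{proof}

\subsection{Definition of the class}
Let $\Phi\in\omega_f$ be integral and fixed by a neat $U=U_V\times U_W$. Pull back \eqref{eq:e} along the $J(F)$-equivariant map
\[
R[J(\A_f)/U]\longrightarrow\bS,\qquad jU\longmapsto\omega(j)\Phi .
\]
By \eqref{eq:ext} this gives the \emph{theta class}
\[
\vartheta_U(\Phi)\in H^q(Y(U),R).
\]
By construction, $\Phi\mapsto\vartheta_U(\Phi)$ commutes with restriction, corestriction and translation. Here corestriction from $U'$ to $U$ acts on vectors by $\sum_{u\in U/U'}\omega(u)$. By linearity we also obtain $\vartheta_U(\Phi)\in H^q(Y(U),\Qb)$ for every algebraic $\Phi$.

\begin{proposition}\label{prop:deRham}
The image of $\vartheta_U(\Phi)$ in $H^q(Y(U),\C)$ is represented by the differential form whose restriction to $X\times X\times\{j\}$ is $\theta(\varphi\otimes\omega(j)\Phi)$.
\end{proposition}

\begin{proof}
Put $\Gamma=J(F)\cap jUj^{-1}$ and $\Phi'=\omega(j)\Phi$. Choose a $\Gamma$-stable even lattice $L$ such that $\hat L$ fixes $\Phi'$. Since the cohomology of $\cL_L$ lies in one degree, the edge map in equivariant cohomology
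\[
H^q_\Gamma(A_{L,\C},\cL_L)\longrightarrow H^q(A_{L,\C},\cL_L)^\Gamma
\]
is bijective. By definition, the component of $\vartheta_U(\Phi)$ in $H^q(\Gamma,\C)$ is obtained by lifting $\Phi'$ through this map and restricting to the origin.

By GAGA and the Poincar\'e and Dolbeault lemmas, the equivariant cohomology is computed by the total complex of
\[
\Omega^\bullet\bigl(X\times X;D^\bullet\otimes\omega_f^{\hat L}\bigr)^\Gamma,
\]
and the edge map is restriction to a point of $X\times X$. By Proposition~\ref{prop:cocycle}, the lift of $\Phi'$ is $\tilde\varphi\otimes\Phi'$. Its restriction to the origin is $\theta(\varphi\otimes\Phi')$.
\end{proof}

\section{The theta correspondence in cohomology}\label{sec:main}

Write $\Theta(\Phi)$ for the map \eqref{eq:kernel} with kernel $\vartheta_U(\Phi)$.

\subsection{Statement and proof of the integral correspondence}
Fix a uniformly integral $\Phi\in\omega_f^p$, and neat levels $U_V^p$ and $U_W^p$ whose product fixes it. Choose a finite set $S$ of places, containing those above $p\infty$, with the following property: at every split $v\notin S$, the character $\nu_E$ is unramified, both levels are $\GL_n(\cO_v)$, and $\Phi$ has the tensor factor $\one_{M_n(\cO_v)}$. Let $\T^S$ be the ring generated by the spherical Hecke operators at the split places outside $S$.

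\begin{theorem}\label{thm:integral}
Let $N$ be an $R$-module and $i\ge0$. For an open subgroup $U_p\subset\GL_n(\cO_p)$ put
\[
\Theta_{U_p}=\Theta(\one_{U_p}\otimes\Phi):\ H^i(Y_V(U_V^pU_p),N)\longrightarrow H^i(Y_W(U_W^pU_p),N).
\]
\begin{enumerate}
\item The map $\Theta_{U_p}$ commutes with $\T^S$.
\item The maps $\Theta_{U_p}$ commute with restriction and corestriction in $U_p$.
\item Their direct limit over $U_p$ is $\GL_n(F_p)$-equivariant.
\end{enumerate}
In particular, taking $N=R/p^m$ and passing to the inverse limit over $m$, we obtain a map of completed cohomology groups which commutes with $\T^S$ and $\GL_n(F_p)$.
\end{theorem}

\begin{proof}
Let $T$ be a spherical Hecke operator at a split place $v\notin S$, and put $T^\vee(g)=T(g^{-1})$. For $\phi=\one_{M_n(\cO_v)}$, formula \eqref{eq:sharp} gives
\[
(\omega(1,T)\phi)^\sharp=T*\phi^\sharp,\qquad(\omega(T^\vee,1)\phi)^\sharp=\phi^\sharp*T .
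\]
These are equal, because $\phi^\sharp$ is bi-invariant under $\GL_n(\cO_v)$ and the spherical Hecke algebra is commutative. The kernel therefore satisfies $(1\otimes T)\vartheta=(T^\vee\otimes1)\vartheta$. Since $T^\vee$ is adjoint to $T$ on $Y_V$, this proves (1).

For $U_p'\subset U_p$ we have
\[
\sum_{u\in U_p/U_p'}\omega(u,1)\one_{U_p'}=\one_{U_p}=\sum_{u\in U_p/U_p'}\omega(1,u)\one_{U_p'} .
\]
Thus corestricting the kernel of level $U_p'$ in either variable gives the restriction of the kernel of level $U_p$ in the other variable. The projection formula now gives (2).

For $g\in\GL_n(F_p)$ we have $\omega(g,g)\one_{U_p}=\one_{gU_pg^{-1}}$. By (2) we may shrink $U_p$ until $gU_pg^{-1}\subset\GL_n(\cO_p)$. Then (3) follows from the compatibility of $\vartheta$ with translation.
\end{proof}

\subsection{The period relation}

\begin{theorem}\label{thm:comparison}
Let $\Phi\in\omega_f$ be algebraic and fixed by a neat $U_V\times U_W$. Let $\iota$ be as in Lemma~\ref{lem:howe}, with values in the $U_V$-invariant forms. There is a constant $c\in\C^\times$, depending only on $G$, $U_V$ and the Haar measures, such that
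\[
\Theta(\Phi)\circ\iota_*=c\cdot(\iota_\Phi)_*\quad\text{on }\cH^i,\ \text{for every }i .
\]
In particular, if $P\subset\cH^\bullet$ is a $\Qb$-subspace and $\iota_*P$ is algebraic, then $(\iota_\Phi)_*(cP)$ is algebraic.
\end{theorem}

\begin{proof}
Let $\mathfrak x$ be the complexified tangent space of $X$ at the base point. Let $\alpha$ be a relative Lie algebra $i$-cochain with values in $\pi_\infty$. At the base point of $X\times X$, write the component of bidegree $(q,i)$ of $\varphi\wedge\pr_1^*\alpha$ as
\begin{equation}\label{eq:star}
\pr_1^*\mathrm{vol}_X\wedge\pr_2^*(\varphi*\alpha),\qquad
\varphi*\alpha\in\textstyle\bigwedge^i\mathfrak x^*\otimes\omega_\infty\otimes\pi_\infty .
\end{equation}
By Proposition~\ref{prop:deRham}, the class $\Theta(\Phi)(\iota_*\alpha)$ is represented by the integral over $Y_V$ of $\theta(\varphi\otimes\Phi)\wedge\pr_1^*\iota(\alpha)$. Up to a positive constant, this is the cochain obtained by applying
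\[
\phi\otimes u\longmapsto\theta_{\phi\otimes\Phi}(\iota u)
\]
to $\varphi*\alpha$. By Lemma~\ref{lem:howe} it equals $\iota_\Phi(Z(\varphi*\alpha))$. Theorem~\ref{thm:arch} below says that $Z(\varphi*\alpha)=c_\infty\alpha$, with $c_\infty\ne0$ independent of $i$ and $\alpha$. This proves the formula. The last assertion holds because $\Theta(\Phi)$ is defined over $\Qb$.
\end{proof}

\subsection{Nonvanishing}
The special Schwartz functions used at $p$ in Theorem~\ref{thm:integral} lose nothing.

\begin{proposition}\label{prop:nonzero}
Let $\sigma$ be an irreducible automorphic representation of $G$, with $\sigma_\infty=\pi_\infty$ and $\sigma_p$ generic, whose theta lift to $H$ is nonzero and cuspidal. Let $u_p\in\sigma_p^{U_p}$ be nonzero. Then there are $u^p\in\sigma_f^p$, a uniformly integral $\Phi$, and tame levels, such that $\Theta_{U_p}\circ\iota_*$ is injective on $\cH^\bullet$, where $\iota(u)=u\otimes u_p\otimes u^p$.
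\end{proposition}

\begin{proof}
By Howe duality at the places above $p$ \cite{Mi}, the argument of Lemma~\ref{lem:howe} shows that the lift factors through $Z_p:\omega_p\otimes\sigma_p\to\sigma_p$. The resulting map on $\omega^p\otimes\sigma^p\otimes\sigma_p$ is nonzero and $H_p$-equivariant. It is therefore nonzero on $\omega^p\otimes\sigma^p\otimes u_p$. Now $Z_p(\one_{U_p}\otimes u_p)=\mathrm{vol}(U_p)u_p$, and the uniformly integral vectors span $\omega_f^p$. So we can arrange that $\iota_{\one_{U_p}\otimes\Phi}\ne0$, and Theorem~\ref{thm:comparison} applies.
\end{proof}

Whether the automorphic lift is nonzero is decided by local conditions and a central $L$-value; see \cite{GQT}.

\section{The archimedean computation}\label{sec:arch}

\begin{theorem}\label{thm:arch}
There is $c_\infty\in\C^\times$ such that $Z(\varphi*\alpha)=c_\infty\alpha$ for every $i$ and every $\alpha\in C^i(\frg_\infty,C_\infty;\pi_\infty)$.
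\end{theorem}

\begin{proof}
The real places contribute a factor $1$, so we omit them and write $G_\infty=\GL_n(\C)^r$. Traces and determinants are taken at each complex place, and exterior products run over all of them. Regard $\alpha$ as a $G_\infty$-equivariant form on $X$ with values in the Hilbert completion of $\pi_\infty$. The differential of $C^\bullet(\frg_\infty,C_\infty;\pi_\infty)$ is zero \cite[II, Prop.~3.1]{BW}. In particular $\alpha$ is closed.

\emph{Step 1: truncation.} Choose smooth functions $f_m$ of the traces and determinants, with $0\le f_m\le1$, which have compact support on the positive Hermitian matrices and tend to $1$ there. Put $\varphi_m=f_m(\xi x)\varphi$. This form is still $J_\infty$-invariant, and at the base point it equals $f_m(x^*x)\varphi$. The integral \eqref{eq:GJ} converges absolutely on matrix coefficients. By dominated convergence, $Z(\varphi_m*\alpha)$ tends weakly to $Z(\varphi*\alpha)$.

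\emph{Step 2: a kernel on $X\times X$.} Let $\kappa_m$ be the value of $\varphi_m$ at $x=1$, so that
\[
\kappa_m=f_m(\xi)\exp(-\tr\xi)\bigwedge_{i,j}d\xi_{ij},\qquad\xi=a^{-1}b .
\]
This form is invariant under the diagonal action of $G_\infty$, and its support is proper over the second factor. It is closed, because the differential of its coefficient is a linear combination of the $d\xi_{ij}$.

By \eqref{eq:sharp} and invariance, $\varphi_m^\sharp(x)=(x,1)^*\kappa_m$ for $x\in G_\infty$. Also $\pi_\infty(x)\alpha=x^*\alpha$. Therefore
\[
\varphi_m^\sharp(x)\wedge\pr_1^*\bigl(\pi_\infty(x)\alpha\bigr)=(x,1)^*(\kappa_m\wedge\pr_1^*\alpha).
\]
Take the component \eqref{eq:star} at the base point and integrate over $x$. For compatible measures on $G_\infty$ and $X$ we get
\begin{equation}\label{eq:fibre}
Z(\varphi_m*\alpha)=\pr_{2*}(\kappa_m\wedge\pr_1^*\alpha).
\end{equation}

\emph{Step 3: homotopy.} Geodesics give a smooth $G_\infty$-equivariant homotopy between $\pr_1$ and $\pr_2$. Hence $\pr_1^*\alpha-\pr_2^*\alpha=d\beta$ for an equivariant form $\beta$ on $X\times X$. By Stokes' theorem, the right side of \eqref{eq:fibre} is
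\[
c_m\alpha\pm d\,\pr_{2*}(\kappa_m\wedge\beta),\qquad c_m=\int_{X\times\{1\}}\kappa_m .
\]
The form $\pr_{2*}(\kappa_m\wedge\beta)$ is smooth and equivariant, so it is a relative Lie algebra cochain and its differential is zero. Thus $Z(\varphi_m*\alpha)=c_m\alpha$.

On $X\times\{1\}$ the matrix $\xi=a^{-1}$ runs over the cone of positive Hermitian matrices. There $\bigwedge d\xi_{ij}$ is a nonzero constant multiple of Lebesgue measure. So $c_m$ tends to a nonzero multiple of $\int_{\xi>0}\exp(-\tr\xi)\,d\xi$, which is finite and positive.
\end{proof}

\section{Applications to the Jacquet--Langlands correspondence}\label{sec:JL}

In this section $F$ is totally imaginary, and $B$ is a quaternion division algebra over $F$ containing $E$. A suitable $K$ exists, for example, whenever the primes ramified in $B$ are unramified over $\Q$. Let $\Pi$ be a cuspidal representation of $\PGL_2(\A)$ which is cohomological for constant coefficients. Suppose that it is the transfer of a representation $\Pi^B$ of $PB^\times(\A)$. Let $Y_B$ and $Y_0$ be the locally symmetric spaces of $PB^\times$ and $\PGL_2$. We assume:

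\begin{itemize}
\item[(NV)] There is a character $\chi$ of $E^\times\A^\times\backslash\A_E^\times$, with $\chi_w(z)=\bar z/z$ at every archimedean place $w$, such that the toric period $\int_{E^\times\A^\times\backslash\A_E^\times}f(t)\chi(t)\,dt$ is nonzero for some $f\in\Pi^B$.
\end{itemize}

By Waldspurger \cite{Wa}, this period is nonzero if and only if $L(1/2,\Pi_E\otimes\chi)\ne0$ and $\Hom_{E_v^\times}(\Pi^B_v\otimes\chi_v,\C)\ne0$ for all $v$.

\subsection{The transfer as a theta lift}
Take $V=B$ and $W=M_2(F)$, regarded as right $E$-modules with the reduced norm. Then $V$ is anisotropic and $W$ is a hyperbolic plane. The elements of $G$ are the maps $g:x\mapsto bxt^{-1}$ with $\mathrm{Nrd}(b)=t\bar t$. We have $\det g=\bar t/t$, and $\ad(g)=b$ defines the adjoint quotient $\ad:G\to PB^\times$. Similarly we have $\ad:H\to\PGL_2$. The pullback of $\Pi_\infty$ is $\pi_\infty$, and
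\[
\cH_0^\bullet=H^\bullet(\mathfrak{pgl}_2(F_\infty),\mathrm{PU}(2)^r;\Pi_\infty)
\]
is a subspace of $\cH^\bullet$. Its dimension in degree $r+i$ is $\binom ri$.

The characters $\chi(t)$ and $\nu_E(\bar t/t)$ agree at infinity. So there is an automorphic character $\mu$ of $\U(1)$, of finite order and trivial at infinity, with $\chi(t)=(\mu\nu_E)(\bar t/t)$. For $f\in\Pi^B$ put
\[
\tilde f(g)=f(\ad\,g)\,\mu(\det g).
\]

\begin{lemma}\label{lem:toric}
The forms $\theta_\phi(\tilde f)$ are cuspidal, and they are not all zero.
\end{lemma}

\begin{proof}
An isotropic basis of $W$ gives a model $\omega=\cS(V^\vee(\A))$, in which $\theta$ is summation over $V^\vee(F)$. By \eqref{eq:levi}, $\omega(g,1)\phi(x)=\nu_E(\det g)\phi(xg)$. A maximal unipotent subgroup of $H$ acts at $x$ through a character indexed by the Hermitian norm of $x$.

As $V$ is anisotropic, only $x=0$ contributes to the constant term. Its contribution is $\phi(0)\int_{[G]}\tilde f\,\nu_E(\det)$, which vanishes because $\pi_\infty$ is infinite-dimensional and irreducible.

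Let $x_0\in V^\vee$ correspond to $1\in B$. Its stabilizer is $T=\{b=t\}\cong E^\times/F^\times$. By Witt's theorem, the Fourier coefficient indexed by the norm of $x_0$ is
\[
\int_{T(\A)\backslash G(\A)}\phi(x_0g)\,(\mu\nu_E)(\det g)\int_{[T]}f(t\,\ad\,g)\chi(t)\,dt\,dg .
\]
By (NV), for some $f$ this is the integral of $\phi$ against a nonzero measure on a closed orbit. It is therefore nonzero for some $\phi$.
\end{proof}

\begin{lemma}\label{lem:split}
Let $\Pi'$ be a cuspidal representation of $\PGL_2(\A)$, or a sum $\lambda\boxplus\lambda^{-1}$ with $\lambda$ unitary. If $\Pi'_v\cong\Pi_v$ for almost all $v$ split in $E$, then $\Pi'$ is $\Pi$ or $\Pi\otimes\eta$.
\end{lemma}

\begin{proof}
Up to finitely many factors, the quotient
\[
\frac{L(s,\Pi\times\Pi')\,L(s,\Pi\times\Pi'\otimes\eta)}{L(s,\Pi\times\Pi)\,L(s,\Pi\times\Pi\otimes\eta)}
\]
is a product over inert places of Euler factors in $Nv^{-2s}$. The Satake parameters are bounded by $Nv^{1/9}$ \cite{KSh}, so the product converges absolutely near $s=1$. The denominator has a pole at $s=1$, hence so does the numerator. The lemma follows from \cite{JS}.
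\end{proof}

The diagonal centre of $J$ acts trivially on $\omega$. Hence $\mu(\det h)^{-1}\theta_\phi(\tilde f)(h)$ depends only on $\ad\,h$. By the Hasse norm theorem it extends to a left $\PGL_2(F)$-invariant function on $\PGL_2(F)\,\ad H(\A)=\ker(\eta\circ\det)$. Extend it by zero to $\PGL_2(\A)$. The result is a cusp form $\mathrm{JL}_\phi(f)$.

The Hecke identity in the proof of Theorem~\ref{thm:integral} shows that $\mathrm{JL}_\phi(f)$ has the same eigenvalues as $f$ at almost all split places. By Lemma~\ref{lem:split},
\begin{equation}\label{eq:JL}
\mathrm{JL}_\phi(f)\in\Pi+\Pi\otimes\eta .
\end{equation}

\subsection{Period matrices in all degrees}
The $\Pi_f$-isotypic part of the cohomology of $Y_0$ is $\Pi_f\otimes\cH_0^\bullet$, and it is defined over $\Qb$ \cite{Cl}. Fix a $\Qb$-form $\Pi_{f,\Qb}$ of $\Pi_f$. The algebraic classes are then $\Pi_{f,\Qb}\otimes P(\Pi)$ for a graded $\Qb$-form $P(\Pi)$ of $\cH_0^\bullet$, which is well defined up to one scalar. Expressing a basis of $P(\Pi)$ in the K\"unneth basis of $\cH_0^\bullet$ gives the period matrices of $\Pi$. Define $P(\Pi^B)$ in the same way from $Y_B$.

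\begin{theorem}\label{thm:JL}
Assume \textup{(NV)}. Then $P(\Pi)=c\cdot P(\Pi^B)$ for some $c\in\C^\times$.
\end{theorem}

\begin{proof}
A vector of $\Pi^B_{f,\Qb}$ gives a map $\iota:\Pi_\infty\to\Pi^B$, and hence a map $\tilde\iota$ into the forms on $G$. The classes $\tilde\iota_*P(\Pi^B)$ are algebraic, since they arise from algebraic classes by pullback and by multiplication by the locally constant function $\mu\circ\det$. By Lemma~\ref{lem:toric} and linearity, we may choose the vector and an algebraic $\Phi$ so that $\tilde\iota_\Phi\ne0$.

Let $\iota':\Pi_\infty\to\Pi+\Pi\otimes\eta$ be the nonzero map obtained from $\tilde\iota_\Phi$ as in \eqref{eq:JL}. By Theorem~\ref{thm:comparison}, the pullback of $\iota'_*(cP(\Pi^B))$ to $Y_W$ is algebraic for some $c\neq0$. Pullback is defined over $\Q$. It is injective on classes supported on the components in the image of $Y_W$, because on the subspaces attached to $\mathrm{SU}(W)$ the map $Y_W\to Y_0$ is a finite covering. So $\iota'_*(cP(\Pi^B))$ is algebraic.

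Projection to an isotypic part and multiplication by $\eta\circ\det$ both preserve algebraic classes. We obtain a nonzero $u\in\Pi_f$ with
\[
u\otimes cP(\Pi^B)\subset\Pi_{f,\Qb}\otimes P(\Pi).
\]
Apply a linear form on $\Pi_f$ which is defined over $\Qb$ and is nonzero on $u$. This shows that a nonzero multiple of $P(\Pi^B)$ lies in $P(\Pi)$. The two spaces have the same dimension, so they are equal.
\end{proof}

\subsection{Hida families}
Let $U_0(p^s)\subset\GL_2(\cO_p)$ be the subgroup of matrices which are upper triangular modulo $p^s$. Let $U_1(p^s)\subset U_0(p^s)$ consist of those whose diagonal entries are congruent modulo $p^s$. For $Y=Y_0$ or $Y_B$ and a neat tame level $U^p$, put
\[
\mathbf M^i(Y,U^p)=\varprojlim_sH^i(Y(U^pU_1(p^s)),\Z_p)^{\mathrm{ord}},
\]
the limit being taken under corestriction. By Hida's control theorem (\cite{Hi}; see also \cite[\S6]{KT}), these are finitely generated modules over $\Lambda=\Z_p[[\cO_p^\times]]$, and there is a Hecke-equivariant spectral sequence
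\begin{equation}\label{eq:control}
\mathrm{Tor}^\Lambda_a(\mathbf M^i(Y,U^p),\Z_p)\Longrightarrow H^{i-a}(Y(U^pU_0(p)),\Z_p)^{\mathrm{ord}} .
\end{equation}
Let $\T^S_\Lambda$ be generated over $\Lambda$ by $\T^S$ and the operators $U_v$ for $v\mid p$. Suppose that $\Pi$ is ordinary, that is, that $\Pi_p^{U_0(p)}$ contains an eigenvector $u_p$ whose $U_v$-eigenvalues are units of $R$. Let $\mathfrak P\subset\T^S_\Lambda$ be the kernel of the corresponding eigencharacter.

\begin{theorem}\label{thm:Hida}
Assume that $\Pi$ is ordinary and that \textup{(NV)} holds with $\chi$ unramified above $p$. For every neat tame level $U^p$ of $\PGL_2$ there are a tame level $U_B^p$, a finite set $S$, an integer $a$, and a $\T^S_\Lambda$-linear map
\[
\mathbf M^{2r}(Y_B,U_B^p)^{\oplus a}\longrightarrow\mathbf M^{2r}(Y_0,U^p)
\]
which is surjective after localization at $\mathfrak P$. In particular, every irreducible component through $\mathfrak P$ of the support of $\mathbf M^{2r}(Y_0,U^p)$ lies in the support of $\mathbf M^{2r}(Y_B,U^p_B)$.
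\end{theorem}

\begin{proof}
We use levels $U_p$ which contain the scalars $\cO_p^\times$, and small tame levels. The map $\ad:Y_W\to Y_0$ is then a fibre bundle over a union of components. Its fibre is a closed oriented $r$-manifold which does not depend on $U_p$. Let $\epsilon\in H^r(Y_W,\Z)$ be the pullback under $\det$ of the orientation class of a fixed arithmetic quotient of $\U(1)$. Define $\Psi:H^\bullet(Y_B,N)\to H^\bullet(Y_0,N)$ by
\[
\Psi(\alpha)=\ad_*\bigl(\epsilon\cup\mu(\det)^{-1}\,\Theta_{U_p}(\mu(\det)\,\ad^*\alpha)\bigr).
\]
At a split place $\ad$ is surjective with central kernel. Moreover $\epsilon$ is invariant under translation, and $\mu$ is unramified at $p$. By Theorem~\ref{thm:integral}, $\Psi$ therefore commutes with $\T^S$, with the Hecke operators at $p$, and with corestriction.

On the image of $Y_W$, the map $\beta\mapsto\ad_*(\epsilon\cup\ad^*\beta)$ is a nonzero scalar. By Proposition~\ref{prop:nonzero}, Lemma~\ref{lem:toric} and \eqref{eq:JL}, we can choose $\Phi$ so that, at level $U_0(p)$ and in degree $2r$, the image of $\Psi$ contains a nonzero class in the ordinary part of $\Pi+\Pi\otimes\eta$.

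Every eigensystem in the cohomology of $Y_0$ is cuspidal or comes from some $\lambda\boxplus\lambda^{-1}$, where $|\lambda|$ is a half-integral power of the norm \cite{Har}. If such a system agrees with $\Pi$ at an unramified place, then $\lambda$ is unitary by \cite{KSh}. By Lemma~\ref{lem:split}, for any $S$ the generalized eigenspace of our eigencharacter in $H^\bullet(Y_0(U^pU_0(p)),\Qb)$ is the ordinary part of $\Pi+\Pi\otimes\eta$. In particular it vanishes above degree $2r$.

The representations $\Pi_f^p$ and $\Pi_f^p\otimes\eta$ are irreducible, and the ordinary line of $\Pi_p$ is unique. Compose $\Psi$ with multiplication by $1$ or $\eta\circ\det$, and with integral Hecke correspondences away from $p$ which land at level $U^p$. Finitely many such composites have images which span the above eigenspace in degree $2r$. Enlarge $S$ to contain the places involved.

We now pass to $\Z_p$-coefficients. We have $H^\bullet(Y,R/p^m)=H^\bullet(Y,\Z/p^m)\otimes R$. Applying a $\Z_p$-linear form on the $p$-adic completion $\hat R$ to one of our maps gives a map with $\Z_p$-coefficients and the same compatibilities. Every saturated finitely generated $\Z_p$-submodule of $\hat R$ is a direct summand. So at level $U_0(p)$ each of our maps is an $\hat R[1/p]$-linear combination of finitely many maps obtained in this way. Taking limits over $s$, we get a $\T^S_\Lambda$-linear map as in the statement, whose counterpart at level $U_0(p)$ is surjective after localization at $\mathfrak P$.

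By \eqref{eq:control}, Nakayama's lemma and descending induction, $\mathbf M^i(Y_0,U^p)_{\mathfrak P}=0$ for $i>2r$, and
\[
\mathbf M^{2r}(Y_0,U^p)_{\mathfrak P}\otimes_\Lambda\Z_p=H^{2r}(Y_0(U^pU_0(p)),\Z_p)_{\mathfrak P}.
\]
The same holds for $Y_B$, since every eigensystem there is that of a character or transfers to a cuspidal representation of $\PGL_2$. Another application of Nakayama's lemma gives the surjectivity.
\end{proof}

\section{A variation for other coefficient systems}\label{sec:variation}

We return to arbitrary $F$ and $n$, and keep the data of Theorem~\ref{thm:integral}. Fix $U_p$, and put $U=U_V^pU_p\times U_W^pU_p$. A smooth $R[U_p]$-module $N$ defines local systems on both $Y_V$ and $Y_W$.

\begin{theorem}\label{thm:coefficients}
The map $\Theta_{U_p}$ extends to $\T^S$-equivariant maps
\[
\Theta_N:H^\bullet(Y_V,N)\longrightarrow H^\bullet(Y_W,N),
\]
which are natural in the smooth $R[U_p]$-module $N$ and commute with connecting homomorphisms up to sign.

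Suppose that $U_p$ is pro-$p$, and let $\mathfrak m$ be a maximal ideal of $\T^S\otimes R$ with residue field $k$. If $\Theta_k$ is bijective after localization at $\mathfrak m$, then so is $\Theta_{N_0\otimes R}$ for every smooth $p$-power torsion $\Z[U_p]$-module $N_0$.
\end{theorem}

\begin{proof}
The free $R$-module $\mathcal N=C^\infty(U_p,R)\otimes\Phi$ is $U$-stable and consists of integral vectors. Pull back \eqref{eq:e} along the map $R[J(\A_f)]\otimes_{R[U]}\mathcal N\to\bS$. By Shapiro's lemma we get a class
\[
\vartheta\in H^q(Y(U),\mathcal N^*).
\]
Here $\mathcal N^*$ is the algebra of $R$-valued measures on $U_p$, on which $(g,h)$ acts by $\delta\mapsto h\delta g^{-1}$. The action of measures on $N$ is thus a map of local systems $\mathcal N^*\otimes\pr_1^*N\to\pr_2^*N$. Define $\Theta_N$ by \eqref{eq:kernel}, using this pairing.

If $U_p$ acts trivially on $N$, a measure acts through its value on $\one_{U_p}$, and we recover $\Theta_{U_p}$. Hecke equivariance is proved as in Theorem~\ref{thm:integral}. Naturality and the compatibility with connecting maps are properties of cup and slant products.

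For the last assertion, note that $R/p$ is local with nil maximal ideal. The localization of $H^i(Y_V,R/p)=H^i(Y_V,\mathbb F_p)\otimes R/p$ at $\mathfrak m$ is a direct summand, hence finite and free over $R/p$. Its reduction is $H^i(Y_V,k)_{\mathfrak m}$. The same holds for $Y_W$, so $\Theta_{R/p}$ is bijective at $\mathfrak m$. A finite $N_0$ is a successive extension of trivial modules $\mathbb F_p$, and $R$ is flat over $\Z$, so the five lemma handles finite $N_0$. The general case follows by taking direct limits, since $Y_V$ and $Y_W$ have finite homotopy type.
\end{proof}

For $N_0=(\Z/p^m)[U_p/U_p']$, the theorem identifies the Hecke modules $H^\bullet(Y_V,R/p^m)_{\mathfrak m}$ and $H^\bullet(Y_W,R/p^m)_{\mathfrak m}$ at every level $U_p'\subset U_p$ and for every $m$, once $\Theta$ identifies them modulo the maximal ideal of $R$ at level $U_p$.

\end{document}
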